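\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\tc}{\mathtt{c}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
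\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On Central Derivatives of Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the twists by $\GL_n$ of a fixed conjugate self-dual cuspidal representation of $\GL_{n+1}$, for $n\ge2$. Globally, we evaluate a first moment of their $L$-functions as a sum of two Euler products, with a power saving error. Locally, we prove that the main term survives prescribed local conditions. This gives infinitely many twists that vanish to order at most one at the center. In particular, over a CM field, a regular algebraic representation has infinitely many regular algebraic twists of analytic rank exactly one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kolyvagin's work on the Birch and Swinnerton-Dyer conjecture needs an auxiliary twist whose $L$-function has a simple zero at the center. Bump--Friedberg--Hoffstein \cite{BFH} and Murty--Murty \cite{MM} proved that such a quadratic twist exists. For twists by ring class characters, which form the case $\GL_2\times\GL_1$ of what follows, see Cornut--Vatsal \cite{CV} and Templier \cite{Tem}. In higher rank, the Gross--Zagier formula is replaced by the arithmetic Gan--Gross--Prasad (AGGP) conjecture \cite{GGP,Zha}. It relates diagonal cycles to simple central zeros of Rankin--Selberg $L$-functions on $\GL_{n+1}\times\GL_n$. The corresponding analytic problem is whether a \emph{given} conjugate self-dual representation of $\GL_{n+1}$ has a twist with such a zero. To our knowledge, this was open for every $n\ge2$.

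Let us recall the setting. Let $E/F$ be a quadratic extension of number fields, with Galois involution $\tc$ and quadratic character $\eta$, and let $\bA=\bA_F$. Put
\[
G_m=\mathrm{Res}_{E/F}\GL_m,\qquad H_m=\GL_{m,F},\qquad G=G_n,\qquad H=H_n,\qquad \chi=\eta^{n+1}.
\]
A unitary cuspidal representation $\pi$ of $G_m(\bA)$ is \emph{Hermitian} if $\pi^\tc\cong\widetilde\pi$ and the partial Asai $L$-function $L^S(s,\pi,\As\otimes\eta^{m+1})$ has a pole at $s=1$. These are the cuspidal representations that come from unitary groups. Every conjugate self-dual cuspidal representation is Hermitian up to a twist by a character. We fix $n\ge2$ and a Hermitian representation $\Pi$ of $G_{n+1}(\bA)$. For a cuspidal representation $\sigma$ of $G(\bA)$, we write $\Lambda(s,\Pi\times\sigma)$ for the complete $L$-function.

The Jacquet--Rallis relative trace formula \cite{JR} averages these $L$-functions over both $\Pi$ and $\sigma$. In \cite{Lu}, Lu twists it by $|\det|^s$ and takes a test function with regular support at one place. A central point then contributes two regular orbits $O^+$ and $O^-$. Their orbital integrals converge without truncation in opposite half-planes, and continue to $s=0$ as Euler products. Locally, the two transfer to the same terms on the unitary groups, up to the sign of the Hermitian space \cite[\S7.4]{Lu}. One therefore expects them to cancel at $s=0$ in a family with root number $-1$, and to leave a logarithm in the derivative. In this article, we carry out this idea with $\Pi$ held fixed.

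\subsection{Global Results}

We impose local conditions on $\sigma$ through a \emph{family} $(S,\Omega)$, see Definition \ref{def:type}. Here $S$ is a finite set of places of $F$, and $\Omega_v$ is a set of representations of $G(F_v)$ for each $v\in S$. For example, $\Omega_v$ can be the set of unramified representations, a single distinguished supercuspidal representation, or a single cohomological representation of sufficiently regular weight. The root number of $\Pi\times\sigma$ is constant on a family, and we denote it by $\varepsilon(\Pi,\Omega)$.

\begin{theorem}[See Theorem \ref{thm:main}]\label{thm:intro1}
Let $(S,\Omega)$ be a family, and let $w\notin S$ be a place that splits in $E$. There are infinitely many Hermitian representations $\sigma$ of $G(\bA)$, unramified outside $S\cup\{w\}$ and with $\sigma_v\in\Omega_v$ for $v\in S$, such that
\[
\ord_{s=1/2}\Lambda(s,\Pi\times\sigma)=\begin{cases}0&\text{if }\varepsilon(\Pi,\Omega)=1,\\ 1&\text{if }\varepsilon(\Pi,\Omega)=-1.\end{cases}
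\]
\end{theorem}

Choosing a family with root number $-1$, we obtain the following answer to the problem above. Weights are defined in Subsection \ref{subsec:auto}.

\begin{theorem}[See Corollary \ref{cor:main}]\label{thm:intro2}
We have the following assertions:
\begin{enumerate}
\item If $n$ is even, then $\Lambda(s,\Pi\times\sigma)$ has a simple zero at $s=1/2$ for infinitely many Hermitian $\sigma$.
\item Let $n\ge2$ be arbitrary. If $F$ is totally real, $E$ is totally imaginary and $\Pi$ is regular algebraic, then $\Lambda(s,\Pi\times\sigma)$ has a simple zero at $s=1/2$ for infinitely many regular algebraic Hermitian $\sigma$.
\item In {\rm(2)}, suppose that the weights of $\Pi$ have gaps at least $C(n,F)$, a constant depending only on $n$ and $F$. If $n$ is odd, suppose also that $\Pi$ is Steinberg at a non-split finite place. Then the weights of $\sigma$ can be taken to interlace those of $\Pi$.
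\end{enumerate}
\end{theorem}

Interlacing is the condition on the weights in the AGGP conjecture with coefficients. Some hypothesis is necessary when $n$ is odd, see Remark \ref{rmk:sign}.

Both theorems come from an asymptotic formula. Let $q$ be the order of the residue field at $w$, and let $N=q^k$. In Subsection \ref{subsec:spectral}, we define an entire function $I_k(s)$. It is a weighted sum of $\Lambda(\frac{1+s}2,\Pi\times\sigma)$ over the members of the family that have level $N$ at $w$.

\begin{theorem}[See Theorem \ref{thm:moment}]\label{thm:intro3}
There are holomorphic functions $M^\pm$, independent of $k$, such that uniformly near $s=0$
\[
I_k(s)=M^+(s)+N^{-(n+1)s}M^-(s)+O\big(N^{-\frac{n-1}2-\frac{n+1}{2}\re s}\big).
\]
If $\varepsilon(\Pi,\Omega)=-1$, then for some constant $c$
\[
I_k'(0)=(n+1)M^+(0)\log N+c+O\big(N^{-\frac{n-1}2}\big).
\]
\end{theorem}

The functions $M^\pm$ take the place of the orbital integrals of $O^\pm$, and Asai $L$-functions of $\Pi$ take the place of the abelian $L$-functions in \cite{Lu}.

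\subsection{Local Results}

The number $M^+(0)$ is the product of a non-zero ratio of $L$-values and finitely many local integrals $M_v(\Phi_v,W_v)$. Here $\Phi_v$ is a test function on $H(F_v)\bs G(F_v)$ that imposes the condition $\Omega_v$, and $W_v$ is a Whittaker function of $\Pi_v$.

\begin{proposition}[See Proposition \ref{prop:local}]
For every non-zero test function $\Phi_v$, there exists $W_v$ such that $M_v(\Phi_v,W_v)\ne0$.
\end{proposition}

No local computation of $M^-$ is needed. When the root number is $-1$, the identity $M^-(0)=-M^+(0)$ follows from Theorem \ref{thm:intro3} itself.

\subsection{Remarks}

Much more is known for central \emph{values}. The restriction argument of Harris--Li \cite{HL} produces non-zero periods on unitary groups, and the global Gan--Gross--Prasad conjecture \cite{BPCZ} converts these into non-zero $L$-values. Moments of central values in higher rank are studied by Nelson--Venkatesh \cite{NV}, Jana--Nunes \cite{JN}, Yang \cite{Yang} and Michel--Ramakrishnan--Yang \cite{MRY}. The case $\varepsilon(\Pi,\Omega)=1$ of Theorem \ref{thm:intro1} overlaps with these works, and the case $\varepsilon(\Pi,\Omega)=-1$ is the new one. For $\GL_3\times\GL_2$ over $\Q$, first moments are also accessible through the Kuznetsov formula \cite{Li}.

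We take the strategy from \cite{Lu}, but the proofs do not invoke its theorems. Selecting a family by a unipotent translate is a device familiar from Michel--Venkatesh \cite{MV}. For $n=1$, logarithmic main terms for translates of a divergent orbit appear in Oh--Shah \cite{OS}. The Euler product in Lemma \ref{lem:euler} is Flicker's \cite{Fli}. Proposition \ref{prop:local} rests on the local unfolding used by Beuzart-Plessis \cite{BP}. Integrable discrete series are used to fix the weight in \cite{MRY} as well.

Our method has one notable limitation. The weight of $\Pi$ in Theorem \ref{thm:intro2}(2) is arbitrary, but the weight of $\sigma$ must have large gaps. In particular, we do not obtain $\sigma$ of trivial weight. The non-triviality of diagonal cycles in the situation of Theorem \ref{thm:intro2}(3) remains conditional on the AGGP conjecture.

The article is organized as follows. Section \ref{sec:prelim} collects notation and known results. In Section \ref{sec:global1}, we find the asymptotics of translated periods of $\Pi$ along $H$. Section \ref{sec:local} contains the local results. In Section \ref{sec:global2}, we compute the moment and prove the main theorems.

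\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}

\begin{itemize}
\item We embed $G_m$ in $G_{m+1}$ by $g\mapsto\diag(g,1)$, and write $[X]=X(F)\bs X(\bA)$ for an algebraic group $X$. The upper triangular unipotent subgroup of $G_m$ is $N_m$, and the center of $H$ is $Z_H$. Right translation is denoted by $\rR$.
\item For $g\in G_m(\bA)$, put $|g|=|\det g|_{\bA_E}^{1/2}$. On $H_m(\bA)$ this is $|\det g|_\bA$. We write $\chi(h)$ for $\chi(\det h)$. Note that $\chi^n=1$.
\item $F^m$ and $F_m$ are the spaces of column and row vectors, and $e_m\in F^m$ is the last basis vector. For a column vector $x$ of length $m$, let $u(x)=\left(\begin{smallmatrix}1_m&x\\0&1\end{smallmatrix}\right)$. Let $\iota(g)={}^tg^{-1}$ and $\phi^\iota=\phi\circ\iota$.
\item Fix a non-trivial character $\psi$ of $\bA_E/(E+\bA)$. It defines a generic character of $N_m(\bA)$ that is trivial on $(N_m\cap H_m)(\bA)$. Fix $\tau\in E\setminus F$. Then $\psi_F(x)=\psi(\tau x)$ is a non-trivial character of $\bA/F$.
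\item Adelic quotients of unipotent groups have volume $1$. Adelic measures are products of local ones, and integral points have volume $1$ outside the finite set $S$ under consideration.
\item For $t>0$, let $[H]^t=\{h\in[H]:|h|=t\}$. We write the measure on $[H]$ as $\mathrm dh\,\mathrm dt/t$, where $\mathrm dh$ is the measure on $[H]^t$. Since $n\ge2$, Siegel's mean value formula gives, for measurable $\cF\ge0$,
\begin{equation}\label{eq:siegel}
\int_{[H]^t}\sum_{\xi\in F_n\setminus\{0\}}\cF(\xi h)\rd h=\vol([H]^1)\,t^{-1}\int_{\bA^n}\cF(x)\rd x.
\end{equation}
\end{itemize}

\subsection{Automorphic representations}\label{subsec:auto}

Elements of a cuspidal representation are smooth vectors. A cusp form in $\Pi$ is bounded together with its derivatives, and its restriction to $[G]$ is rapidly decreasing. We use the following known results.

\begin{enumerate}
\item[(F1)] A unitary cuspidal representation $\pi$ of $G_m(\bA)$ is Hermitian if and only if its central character is trivial on $\bA^\times$ and the period $\int_{\bA^\times\bs[H_m]}\varphi(h)\eta^{m+1}(\det h)\rd h$ is non-zero for some $\varphi\in\pi$ \cite{Fli,FZ}.
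\item[(F2)] The function $L^S(s,\Pi,\As\otimes\chi)$ is meromorphic, and it has neither zeros nor poles on $\re s=1$. Indeed,
\[
L^S(s,\Pi\times\Pi^\tc)=L^S(s,\Pi,\As\otimes\chi)\,L^S(s,\Pi,\As\otimes\chi\eta).
\]
On that line, the left side has only a simple pole at $s=1$ \cite{JS}, and neither factor vanishes \cite[Theorem 5.1]{Sha}. The pole belongs to the second factor because $\Pi$ is Hermitian.
\item[(F3)] For $K$-finite cusp forms $\phi\in\Pi$ and $\varphi\in\sigma$, the integral $\int_{[G]}\phi(g)\varphi(g)|g|^s\rd g$ is the product of $\Lambda(\frac{1+s}2,\Pi\times\sigma)$ and an entire function \cite{JPSS,Jac09}. If $\sigma$ is Hermitian, the functional equation gives
\begin{equation}\label{eq:parity}
(-1)^{\ord_{s=1/2}\Lambda(s,\Pi\times\sigma)}=\prod_v\varepsilon(\tfrac12,\Pi_v\times\sigma_v,\psi_v).
\end{equation}
\end{enumerate}

A \emph{weight} for $\GL_m(\C)$ is a sequence $a=(a_1>\dots>a_m)$ in $\frac{m-1}2+\Z$. Let $\gap(a)=\min_i(a_i-a_{i+1})$. Let $\pi_a$ be the representation unitarily induced from the characters $(z/\bar z)^{a_i}$. Over a CM field, a Hermitian representation is regular algebraic exactly when all its archimedean components have this form. Weights $a$ for $\GL_{n+1}(\C)$ and $b$ for $\GL_n(\C)$ \emph{interlace} if
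\[
a_1>-b_n>a_2>-b_{n-1}>\dots>-b_1>a_{n+1}.
\]

\subsection{Function spaces}\label{subsec:spaces}

Put $d=n[F:\Q]+1$. For a cusp form $\phi$ on $G_{n+1}(\bA)$, let
\[
\|\phi\|=\max_X\sup_g|\rR(X)\phi(g)|,
\]
where $X$ runs through the monomials of degree at most $d$ in a fixed basis of the archimedean Lie algebra. For archimedean $v$ and $g\in G(F_v)$, let $\|g\|$ be the larger of the operator norms of $g$ and $g^{-1}$, and put $\|g\|_H=\inf_{h\in H(F_v)}\|hg\|$. Then
\begin{equation}\label{eq:growth}
\|\rR(g)\phi\|\ll\|g\|^{2d}\|\phi\|,\qquad |g|^{\re s}\le\|g\|^n\quad\text{for }|\re s|\le\tfrac12.
\end{equation}

Let $\cC_v$ be the space of smooth functions $\Phi$ on $G(F_v)$ with $\Phi(hg)=\chi(h)\Phi(g)$ for $h\in H(F_v)$, subject to the following condition. If $v$ is finite, $\Phi$ has compact support modulo $H(F_v)$. If $v$ is archimedean, $\Phi$ and all its right derivatives are $O(\|g\|_H^{-R})$. If $v$ is finite and unramified in $E$, let $\Phi_v^0\in\cC_v$ be the function supported on $H(F_v)G(\cO_v)$ that equals $1$ on $G(\cO_v)$.

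We fix the exponent $R$, depending only on $n$ and $F$, so large that the following hold.
\begin{enumerate}
\item[(R1)] For archimedean $v$, the function $\|g\|_H^{2d+n-R}$ is integrable on $H(F_v)\bs G(F_v)$.
\item[(R2)] Let $N'$ be the unipotent radical of a standard parabolic subgroup of $G$, and let $\Phi\in\cC_v$. Then $u\mapsto\Phi(ug)$ is integrable on $(N'\cap H)(F_v)\bs N'(F_v)$, locally uniformly in $g$.
\item[(R3)] Let $\Phi=\bigotimes_v\Phi_v$, with $\Phi_v\in\cC_v$ equal to $\Phi_v^0$ for almost all $v$. Then the series
\[
\Theta_\Phi(g)=\sum_{\gamma\in H(F)\bs G(F)}\Phi(\gamma g)
\]
converges absolutely and has uniform moderate growth. The series of absolute values has moderate growth.
\end{enumerate}
Condition (R1) holds for large $R$ because volumes grow polynomially in $\|g\|_H$. For the other two, use the closed embedding $\nu(g)=(g^\tc)^{-1}g$ of $H\bs G$ into $G$, which satisfies $\|\nu(g)\|\le\|g\|_H^2$. It identifies the affine space $(N'\cap H)\bs N'$ with a closed subvariety of $N'$, and this gives (R2). It also bounds the series in (R3) by a lattice sum in the matrix algebra $M_n(E)$.

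\section{Global Theory I: The two regular terms}\label{sec:global1}

Let $w$ be a finite place of $F$ that splits in $E$ and at which $\Pi$ is unramified. Let $\varpi$ be a uniformizer of $F_w$, and let $q$ be the order of the residue field. For $k\ge1$, put
\[
N=q^k,\qquad u_k=u(\varpi^{-k}e_n)\in H_{n+1}(F_w),\qquad \delta=\frac{n-1}{n+1}.
\]
Fix a compact open subgroup $J$ of $G_{n+1}(\bA_f)$ containing $G_{n+1}(\cO_w)$. In this section, $\phi\in\Pi$ is fixed by $J$. The implied constants may depend on $J$ and $w$, but not on $\phi$, $k$ or $t$. All the results apply equally to $\phi^\iota$, which lies in the Hermitian representation $\widetilde\Pi$.

\subsection{Periods along $[H]^t$}

Define
\[
p_k(\phi,t)=\int_{[H]^t}\phi(hu_k)\chi(h)\rd h,\qquad
m(\phi,t)=\int_{[H]^t}\int_{F^n\bs\bA^n}\phi(u(x)h)\chi(h)\rd x\rd h.
\]

\begin{lemma}\label{lem:key}
For all $t>0$ and $k\ge1$, we have the following assertions:
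\begin{enumerate}
\item $m(\phi,t)\ll\min(1,t^{-1})\|\phi\|$.
\item $p_k(\phi,t)-m(\phi,t)\ll t^{-1}N^{-n}\|\phi\|$.
\item $p_k(\phi,t)=p_k(\phi^\iota,t^{-1}N^{-n-1})$.
\end{enumerate}
\end{lemma}

We first bound two kinds of Fourier coefficients. For $\xi\in F_n$, put
\[
\phi_\xi(g)=\int_{F^n\bs\bA^n}\phi(u(x)g)\psi_F(-\xi x)\rd x,\qquad
\phi'_\xi(g)=\int_{E^n\bs\bA_E^n}\phi(u(x)g)\psi(-\xi x)\rd x.
\]
For $h\in H(\bA)$ and $y\in\bA^n$, we have $hu(y)=u(hy)h$. Hence
\[
\phi_\xi(hu(y))=\psi_F(\xi hy)\phi_\xi(h),\qquad \phi'_\xi(hu(\tau y))=\psi_F(\xi hy)\phi'_\xi(h).
\]
Let $y$ run through a small compact open subgroup of $\bA_f^n$. We see that $\phi_\xi(h)$ and $\phi'_\xi(h)$ vanish unless the finite part of $\xi h$ lies in a compact open subgroup $L$, which depends only on $J$. Differentiating $d$ times in $y_\infty$, we then get
\begin{equation}\label{eq:coeff}
|\phi_\xi(h)|+|\phi'_\xi(h)|\ll\|\phi\|\,\cF(\xi h),\qquad \cF(z)=1_L(z_f)(1+\|z_\infty\|)^{-d}.
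\end{equation}
The function $\cF$ is integrable on $\bA^n$ by the choice of $d$.

\begin{proof}[Proof of (1)]
The bound $m(\phi,t)\ll\|\phi\|$ is clear. The characters of $E^n\bs\bA_E^n$ that are trivial on $\bA^n$ are the $x\mapsto\psi(\xi x)$ with $\xi\in F_n$. Since $\phi$ is cuspidal, $\phi'_0=0$, and so
\begin{equation}\label{eq:const}
\phi_0(h)=\sum_{\xi\in F_n\setminus\{0\}}\phi'_\xi(h).
\end{equation}
Now \eqref{eq:coeff} and \eqref{eq:siegel} give $m(\phi,t)\ll t^{-1}\|\phi\|$.
\end{proof}

\begin{proof}[Proof of (2)]
Replace $h$ by $h\kappa$ and average over $\kappa\in H(\cO_w)$. We have $\chi(\kappa)=1$ and
\[
\phi(h\kappa u_k)=\phi(hu(\varpi^{-k}\kappa e_n))=\sum_{\xi\in F_n}\phi_\xi(h)\psi_F(\varpi^{-k}\xi h_w\kappa e_n).
\]
The term $\xi=0$ contributes $m(\phi,t)$. The vector $\kappa e_n$ is uniformly distributed in $\cO_w^n\setminus\varpi\cO_w^n$. So the average of the last character vanishes unless $\xi h_w\in\varpi^{k-c}\cO_w^n$, where $c$ depends only on $\psi_F$.

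Let $\cF_k$ be the product of $\cF$ and the characteristic function of this condition at $w$. Then $\int\cF_k\ll N^{-n}$. By \eqref{eq:coeff} and \eqref{eq:siegel}, the terms $\xi\ne0$ contribute $O(t^{-1}N^{-n}\|\phi\|)$.
\end{proof}

\begin{proof}[Proof of (3)]
Put $y=\varpi^{-k}$. In $\GL_2(F_w)$ we have
\[
\begin{pmatrix}1&y\\0&1\end{pmatrix}=\begin{pmatrix}-y&0\\0&y^{-1}\end{pmatrix}\begin{pmatrix}1&0\\-y&1\end{pmatrix}\begin{pmatrix}-y^{-1}&-1\\-1&0\end{pmatrix}.
\]
Place this identity in the lower right corner of $\GL_{n+1}$. It shows that
\[
u_k\in y^{-1}a_k\,\iota(u_k)\,H_{n+1}(\cO_w),\qquad a_k=\diag(y1_{n-1},-y^2)\in H(F_w).
\]
The central character of $\Pi$ is trivial on $\bA^\times$ by (F1). Therefore $\phi(hu_k)=\phi^\iota(\iota(ha_k)u_k)$. We have $|a_k|=N^{n+1}$, and $\chi(a_k)=1$ because $w$ splits. The change of variable $h\mapsto\iota(ha_k)$ gives the assertion.
\end{proof}

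\subsection{The regular term}

Define
\[
P_k(\phi,s)=\int_0^\infty p_k(\phi,t)t^s\frac{\mathrm dt}t,\qquad Z(\phi,s)=\int_0^\infty m(\phi,t)t^s\frac{\mathrm dt}t.
\]
The function $P_k(\phi,s)$ is entire. The function $m(\phi,t)$ is bounded, and it decreases rapidly as $t\to\infty$, so $Z(\phi,s)$ converges for $\re s>0$. Thus $Z(\phi,s)$ and $Z(\phi^\iota,-s)$ are initially defined in opposite half-planes.

For a $\psi_v$-Whittaker function $W_v$ of $\Pi_v$, put
\[
Z_v(W_v,s)=\int_{(N_n\cap H)(F_v)\bs H(F_v)}W_v(h)\chi(h)|h|^s\rd h.
\]
Since $\Pi_v$ is unitary and generic, its exponents are less than some $\theta<\frac12$ in absolute value. We use the usual gauge estimate for $W_v$, see \cite{JS,Fli,BP2}. In the coordinates $y_j=a_j/a_{j+1}$ on the diagonal torus, with $a_{n+1}=1$, it bounds the integrand against $\prod_j\mathrm d^\times y_j$ by a rapidly decreasing function times $\prod_j|y_j|^{j(1+\re s-2\theta)}$. So $Z_v(W_v,s)$ converges absolutely, and is holomorphic, in a neighborhood of $\re s\ge0$.

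\begin{lemma}\label{lem:euler}
Suppose that $\phi$ is factorizable, with Whittaker function $\prod_vW_v$. Let $S$ be a finite set of places, containing the archimedean ones, outside which $E/F$, $\psi$ and $W_v$ are unramified and $W_v(1)=1$. Then
\[
Z(\phi,s)=\frac{L^S(1+s,\Pi,\As\otimes\chi)}{L^S((n+1)(1+s),\chi)}\prod_{v\in S}Z_v(W_v,s).
\]
In particular, $Z(\phi,s)$ continues holomorphically across the line $\re s=0$.
\end{lemma}

\begin{proof}
Let $\re s$ be large. Insert \eqref{eq:const}, unfold the sum over $\xi$, and repeat along the columns of $N_n$, as in \cite[\S2]{Fli}. This gives $Z(\phi,s)=\prod_vZ_v(W_v,s)$.

For $v\notin S$, Flicker's unramified integral over $H_{n+1}(F_v)$ equals $L_v(1+s,\Pi,\As\otimes\chi)$ \cite[\S3]{Fli}. By the Iwasawa decomposition, it is the product of $Z_v(W_v,s)$ and the integral over the center. The latter is $L_v((n+1)(1+s),\chi^{n+1})$, and $\chi^{n+1}=\chi$. This proves the formula. The last assertion follows from (F2).
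\end{proof}

\begin{proposition}\label{prop:decay}
If $\phi$ is factorizable, then $m(\phi,t)\ll t^\delta\|\phi\|$ for $t\le1$. Consequently, the integral $Z(\phi,s)$ converges for $\re s>-\delta$, and it is $O(\|\phi\|)$ for $|\re s|\le\delta/2$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:key}(2) to $\phi$ and to $\phi^\iota$, and use Lemma \ref{lem:key}(3). We get
\[
m(\phi,t)-m(\phi^\iota,t^{-1}N^{-n-1})\ll(t^{-1}N^{-n}+tN)\|\phi\|.
\]
Put $Q=q^{n+1}$. Replacing $(t,k)$ by $(t/Q,k+1)$ does not change the second term on the left. Subtract the two estimates, and choose $k$ with $N\asymp t^{-2/(n+1)}$. This gives
\[
m(\phi,t)-m(\phi,t/Q)\ll t^\delta\|\phi\|\qquad(t\le1).
\]
So the limit $m_0(t)=\lim_{j\to\infty}m(\phi,t/Q^j)$ exists and is continuous. It satisfies $m_0(Qt)=m_0(t)$ and $m(\phi,t)-m_0(t)\ll t^\delta\|\phi\|$ for $t\le1$. It follows that
\[
Z(\phi,s)-\frac1{1-Q^{-s}}\int_{1/Q}^1m_0(t)t^s\frac{\mathrm dt}t
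\]
is holomorphic for $\re s>-\delta$. By Lemma \ref{lem:euler}, the last integral vanishes whenever $Q^s=1$. These values are the Fourier coefficients of $m_0$ on $\R_{>0}/Q^\Z$, so $m_0=0$. The remaining assertions follow from this and Lemma \ref{lem:key}(1).
\end{proof}

\subsection{Asymptotics of the translated period}

\begin{theorem}\label{thm:period}
Let $\phi$ be factorizable, and put $T=N^{-(n+1)/2}$. Uniformly for $|\re s|\le\delta/2$, we have
\[
T^{-s}P_k(\phi,s)=T^{-s}Z(\phi,s)+T^sZ(\phi^\iota,-s)+O\big(N^{-\frac{n-1}2}\|\phi\|\big).
\]
\end{theorem}

\begin{proof}
Note that $T^\delta=T^{-1}N^{-n}=N^{-(n-1)/2}$. We use Lemma \ref{lem:key}(2) for $t\ge T$, and Proposition \ref{prop:decay} for $t\le T$. They give
\begin{equation}\label{eq:half}
\int_T^\infty p_k(\phi,t)t^s\frac{\mathrm dt}t=Z(\phi,s)+O\big(T^{\delta+\re s}\|\phi\|\big).
\end{equation}
By Lemma \ref{lem:key}(3) and the substitution $t\mapsto T^2/t$,
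\[
\int_0^Tp_k(\phi,t)t^s\frac{\mathrm dt}t=T^{2s}\int_T^\infty p_k(\phi^\iota,t)t^{-s}\frac{\mathrm dt}t.
\]
Apply \eqref{eq:half} to $(\phi^\iota,-s)$, add the two parts, and multiply by $T^{-s}$.
\end{proof}

\section{Local Theory: Test functions and root numbers}\label{sec:local}

In this section, $v$ is a place of $F$. We identify algebraic groups with their groups of $F_v$-points.

\subsection{Non-vanishing of the regular term}

For $\Phi\in\cC_v$ and a Whittaker function $W$ of $\Pi_v$, put
\[
M_v(\Phi,W)=\int_{H\bs G}\Phi(g)Z_v(\rR(g)W,0)\rd g,
\]
whenever the integral converges absolutely.

\begin{proposition}\label{prop:local}
If $\Phi\ne0$, there exists $W$ such that $M_v(\Phi,W)$ converges absolutely and is non-zero.
\end{proposition}

\begin{proof}
For $1\le j\le n$, let $N^{(j)}$ be the unipotent radical of the standard parabolic subgroup of $G$ of type $(j,1,\dots,1)$. Put
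\[
\Phi_j(g)=\int_{(N^{(j)}\cap H)\bs N^{(j)}}\Phi(ug)\psi(u)\rd u.
\]
These functions are continuous by (R2), and $\Phi_n=\Phi$. We claim that $\Phi_j\ne0$ implies $\Phi_{j-1}\ne0$.

The mirabolic subgroup of $H_j$ normalizes $N^{(j)}$ and fixes its character $\psi$. So $\Phi_j$ transforms on the left under this subgroup by a character, which is trivial on its unipotent radical. For $h\in H_{j-1}$, we therefore have
\[
\Phi_{j-1}(hg)=c(h)\int_{F_v^{j-1}\bs E_v^{j-1}}\Phi_j(u(x)g)\,\psi({}^te_{j-1}hx)\rd x
\]
with $c(h)\ne0$. The row vector ${}^te_{j-1}h$ takes every non-zero value. Thus the characters $x\mapsto\psi({}^te_{j-1}hx)$ exhaust the non-trivial characters of $F_v^{j-1}\bs E_v^{j-1}$.

If $\Phi_{j-1}=0$, then the Fourier transform of the integrable continuous function $x\mapsto\Phi_j(u(x)g)$ vanishes away from the origin. By continuity it vanishes everywhere, and so $\Phi_j=0$. This proves the claim. Hence $\Phi_1\ne0$.

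The Kirillov model of a unitary generic representation of a general linear group contains all smooth functions that are compactly supported modulo the unipotent subgroup. See \cite{GK} for finite places and \cite{Jac10,Kem} for archimedean places. So we can choose $W$ such that $W|_G$ is compactly supported modulo $N_n$ and $\int_{N_n\bs G}\Phi_1(g)W(g)\rd g\ne0$. If $v$ splits, we take a product of two such functions. By (R2) and Fubini's theorem,
\[
M_v(\Phi,W)=\int_{(N_n\cap H)\bs G}\Phi(g)W(g)\rd g=\int_{N_n\bs G}\Phi_1(g)W(g)\rd g\ne0.\qedhere
\]
\end{proof}

\subsection{Local types}

We recall two results on the symmetric space $\GL_n(\R)\bs\GL_n(\C)$.

First, for every weight $b$, the representation $\pi_b$ occurs discretely in $L^2(\GL_n(\R)\bs\GL_n(\C),\mathrm{sgn}^{n+1})$. This follows from the Plancherel formula of Beuzart-Plessis \cite{BP}, after a twist by a character of $\C^\times$, because $\pi_b$ is the base change of a discrete series.

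Second, there is a constant $c(n)>0$ such that every $K$-finite function in this subrepresentation is
\[
O\big(\|g\|_H^{-c(n)\gap(b)}\big).
\]
This is a case of the estimate of Kassel--Kobayashi \cite[Proposition 5.1]{KK} for discrete series of reductive symmetric spaces, which builds on work of Flensted-Jensen and Oshima. We put $C(n,F)=R/c(n)$.

A representation of $\GL_m(E_v)$ is called \emph{distinguished} if it has a non-zero $(\GL_m(F_v),\chi)$-equivariant linear form.

\begin{definition}\label{def:type}
A \emph{type} at $v$ is a set $\Omega_v$ of irreducible representations of $G(F_v)$ of one of the following kinds.
\begin{enumerate}
\item The place $v$ is finite and unramified in $E$, and $\Omega_v$ consists of the unramified representations.
\item The place $v$ is finite and split, and $\Omega_v$ consists of the $\rho\boxtimes\widetilde\rho$ with $\rho$ in a given Bernstein component of $\GL_n(F_v)$.
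\item The place $v$ is finite and non-split, and $\Omega_v=\{\rho_1\times\dots\times\rho_r\}$. Here the $\rho_i$ are distinguished supercuspidal representations, no two of which are unramified twists of each other.
\item The place $v$ is archimedean and split, and $\Omega_v$ consists of all representations.
\item The place $v$ is archimedean and non-split, and $\Omega_v=\{\pi_b\}$ with $\gap(b)\ge C(n,F)$.
\end{enumerate}
A \emph{family} $(S,\Omega)$ consists of a finite set $S$ of places and a type $\Omega_v$ for each $v\in S$. We require that $S$ contain the archimedean places and the places where $E$ or $\Pi$ ramifies. We also require that some $\Omega_v$ consist of supercuspidal representations.
\end{definition}

Types exist at every place. In (3), one can take $n$ characters of $E_v^\times$ that restrict to $\chi_v$ and have distinct conductors. The last requirement can be met by adding a split place to $S$. Adding to $S$ a place of kind (1) does not change the conditions imposed on $\sigma$.

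\begin{lemma}\label{lem:type}
For every type $\Omega_v$, there is a non-zero $\Phi_v\in\cC_v$ with the following property.
\begin{itemize}
\item In case {\rm(1)}, $\Phi_v$ is fixed by $G(\cO_v)$.
\item In cases {\rm(2)} and {\rm(3)}, $\Phi_v\in z\,\cC_v$. Here $z$ is an element of the Bernstein center that is supported on the component containing $\Omega_v$, and that vanishes on all conjugate self-dual irreducible representations outside $\Omega_v$.
\item In case {\rm(5)}, $\Phi_v$ has the infinitesimal character of $\pi_b$. Moreover, $\pi_b$ is the only irreducible unitary generic representation with this infinitesimal character.
\end{itemize}
\end{lemma}

\begin{proof}
In case (1) take $\Phi_v^0$, and in case (4) take any non-zero function. In case (2), let $z$ be the idempotent of the component. Then $z\,\cC_v\ne0$, because $\rho\boxtimes\widetilde\rho$ is a quotient of $\cC_v=C_c^\infty(\GL_n(F_v))$.

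Consider case (3), and put $\rho=\rho_1\times\dots\times\rho_r$. The irreducible representations in its component are the $\rho_1\nu_1\times\dots\times\rho_r\nu_r$ with unramified characters $\nu_i$. Each $\rho_i$ is conjugate self-dual \cite{Fli91}. So such a product is conjugate self-dual only if $\rho_i\nu_i^2\cong\rho_i$ for all $i$, which leaves finitely many possibilities. Hence there is a $z$ as required with $z(\rho)=1$.

Integration over the closed $H$-orbit in the flag variety shows that $\rho$ is distinguished. The same then holds for $\widetilde\rho\cong\rho^\tc$. By Frobenius reciprocity $\rho$ is a quotient of $\cC_v$, and so $z\,\cC_v\ne0$.

In case (5), take a non-zero $K$-finite function in the discrete series above. Its derivatives are again such functions, so it lies in $\cC_v$. A unitary generic representation of $\GL_n(\C)$ is an irreducible principal series, induced from characters $(z/\bar z)^{b_i'}(z\bar z)^{s_i}$ with $|\re s_i|<\frac12$. If it has the infinitesimal character of $\pi_b$, then
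\[
\{b_i'+s_i\}=\{b_j\}=\{b_i'-s_i\}.
\]
Thus $2s_i\in\Z$, so $s_i=0$ and the representation is $\pi_b$.
\end{proof}

\subsection{Root numbers}

Let $\sigma$ be Hermitian, and put $\varepsilon_v=\varepsilon(\frac12,\Pi_v\times\sigma_v,\psi_v)$. Since $\psi^\tc=\psi^{-1}$, conjugate self-duality gives $\varepsilon_v=\pm1$, and $\varepsilon_v=1$ when $v$ splits. Both central characters are trivial on $F_v^\times$. So $\varepsilon_v$ does not depend on the choice of $\psi_v$ among the characters trivial on $F_v$.

If $v$ is inert and $\sigma_v$ is unramified, the formula for unramified twists gives $\varepsilon_v=\varepsilon(\frac12,\Pi_v,\psi_v)^n$. This equals $1$ when $\Pi_v$ is also unramified. The other types at non-split places consist of a single representation. Thus in every case, $\varepsilon_v$ depends only on the type of $\sigma_v$. For a family $(S,\Omega)$, we put $\varepsilon(\Pi,\Omega)=\prod_{v\in S}\varepsilon_v$.

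\begin{lemma}\label{lem:sign}
Let $v$ be non-split. In each of the following cases, both values $\varepsilon_v=\pm1$ are attained by types at $v$.
\begin{enumerate}
\item $n$ is even, $v$ is finite and inert, and $\Pi_v$ is unramified.
\item $n$ is odd, $v$ is finite, and $\Pi_v$ is the Steinberg representation.
\item $v$ is archimedean, and $\Pi_v=\pi_a$ for some weight $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
For finite $v$, we use the types $\xi_1\times\dots\times\xi_n$, where the $\xi_i$ are characters with $\xi_i|_{F_v^\times}=\chi_v$ and distinct conductor exponents $a(\xi_i)$. By Fr\"ohlich--Queyrut \cite{FQ}, $\varepsilon(\frac12,\xi,\psi_v)=1$ if $\xi$ is trivial on $F_v^\times$.

In case (1), we may take $\psi_v$ unramified. Each $\xi_i$ is the product of the unramified quadratic character and a character trivial on $F_v^\times$. So $\varepsilon(\frac12,\xi_i,\psi_v)=(-1)^{a(\xi_i)}$. The central character of $\Pi_v$ is trivial and $n+1$ is odd, hence
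\[
\varepsilon_v=\prod_i\varepsilon(\tfrac12,\xi_i,\psi_v)^{n+1}=(-1)^{\sum_ia(\xi_i)}.
\]
Every positive conductor exponent occurs, so both signs are attained.

In case (2), $\chi_v=1$. The factor $\varepsilon(\frac12,\Pi_v\otimes\xi,\psi_v)$ equals $1$ if $\xi$ is ramified, and it equals $(-1)^n=-1$ if $\xi=1$. Take $\xi_2,\dots,\xi_n$ ramified, and take $\xi_1$ either ramified or trivial.

In case (3), we may choose $\psi_v$ so that $\varepsilon(\frac12,(z/\bar z)^x,\psi_v)=\mathrm{sgn}(x)$ for $x\in\frac12+\Z$. Then $\varepsilon_v=\prod_{i,j}\mathrm{sgn}(a_i+b_j)$. Fix $b_2,\dots,b_n$ very negative and far apart. The two choices $b_1=-a_1\pm\frac12$ give opposite signs.
\end{proof}

\begin{remark}\label{rmk:sign}
Suppose that $n$ is odd, that all archimedean places split, and that $\Pi$ is unramified at all non-split places. At each non-split place, the parameter of $\Pi_v$ is then the sum of a representation and its conjugate dual. So every Hermitian twist has root number $1$, and no twist has a simple central zero.
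\end{remark}

\section{Global Theory II: The first moment}\label{sec:global2}

Fix a family $(S,\Omega)$ and a split place $w\notin S$. After rescaling $\psi$ by an element of $F^\times$, we may assume that it is unramified at $w$. After enlarging $S$ by places of kind (1), we may assume that it is unramified outside $S$.

Choose non-zero $\Phi_v\in\cC_v$ for $v\in S$ as in Lemma \ref{lem:type}, and put $\Phi_S=\bigotimes_{v\in S}\Phi_v$. Choose $W_v$ for $v\in S$ as in Proposition \ref{prop:local}. Let $\phi\in\Pi$ be the factorizable cusp form whose Whittaker function has these components at $S$, and the normalized spherical components elsewhere.

\subsection{Spectral expansion}\label{subsec:spectral}

The vector $\rR(u_k)\phi$ is fixed by the group
\[
J_k=\{g\in G(\cO_w):ge_n\equiv e_n\bmod\varpi^k\}.
\]
Let $\Phi_{w,k}\in\cC_w$ be the multiple of the characteristic function of $H(F_w)J_k$ that has integral $1$ over $H(F_w)\bs G(F_w)$. Let $\Theta_k$ be the series of (R3) attached to $\Phi_S\otimes\Phi_{w,k}\otimes\bigotimes_{v\notin S\cup\{w\}}\Phi_v^0$. We define
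\[
I_k(s)=\int_{[G]}\phi(gu_k)\Theta_k(g)|g|^s\rd g.
\]
This integral converges absolutely for all $s$. By (R3), we may unfold $\Theta_k$, and we obtain
\begin{equation}\label{eq:unfold}
I_k(s)=\int_{H(F_S)\bs G(F_S)}\Phi_S(g)|g|^sP_k(\rR(g)\phi,s)\rd g.
\end{equation}

\begin{proposition}\label{prop:spectral}
There is an expansion $I_k(s)=\sum_\sigma I_{k,\sigma}(s)$, which converges absolutely and locally uniformly, with the following properties:
\begin{enumerate}
\item The sum runs through Hermitian representations $\sigma$ of $G(\bA)$ that are unramified outside $S\cup\{w\}$, have a non-zero $J_k$-fixed vector, and satisfy $\sigma_v\in\Omega_v$ for $v\in S$.
\item Each $I_{k,\sigma}$ is entire, and $\ord_{s=0}I_{k,\sigma}(s)\ge\ord_{s=1/2}\Lambda(s,\Pi\times\sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\chi^n=1$, the function $\Theta_k$ is invariant under $Z_H(\bA)$. At one finite place, $\Phi_v$ lies in a supercuspidal Bernstein component, so all proper constant terms of $\Theta_k$ vanish. A cuspidal function of uniform moderate growth is rapidly decreasing modulo the center \cite[\S I.2]{MW}. Hence $\Theta_k$ lies in the cuspidal subspace of $L^2(Z_H(\bA)\bs[G])$, and we can write $\Theta_k=\sum_\sigma\Theta_{k,\sigma}$.

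The function
\[
\phi_s(g)=\int_{[Z_H]}\phi(zgu_k)|zg|^s\rd z
\]
is an entire function of $s$ with values in $L^2(Z_H(\bA)\bs[G])$. Put $I_{k,\sigma}(s)=\int\phi_s\,\Theta_{k,\sigma}$. The expansion and its convergence follow from the Cauchy--Schwarz inequality. The function $I_{k,\sigma}$ depends continuously on $\phi$ and on $\Theta_{k,\sigma}$, so (2) follows from (F3) by the density of $K$-finite vectors.

Suppose that $\Theta_{k,\sigma}\ne0$. Then $\Theta_k$ pairs non-trivially with a cusp form in $\sigma$. Unfolding this pairing, we see that the period in (F1) is non-zero on $\sigma$. So $\sigma$ is Hermitian, and in particular its local components are conjugate self-dual. The map $\Phi\mapsto\Theta_\Phi$ and the projection to $\sigma$ commute with right translations, with the Bernstein centers, and with the center of the enveloping algebra. The rest of (1) now follows from Lemma \ref{lem:type}.
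\end{proof}

\subsection{Geometric expansion}

For $|\re s|\le\delta/2$, define
\begin{align*}
M^+(s)&=\int_{H(F_S)\bs G(F_S)}\Phi_S(g)|g|^sZ(\rR(g)\phi,s)\rd g,\\
M^-(s)&=\int_{H(F_S)\bs G(F_S)}\Phi_S(g)|g|^sZ((\rR(g)\phi)^\iota,-s)\rd g.
\end{align*}
Both integrands are left invariant under $H(F_S)$.

\begin{theorem}\label{thm:moment}
The integrals $M^\pm(s)$ converge absolutely and are holomorphic for $|\re s|<\delta/2$. We have the following assertions:
\begin{enumerate}
\item Uniformly in this strip,
\[
N^{\frac{n+1}2s}I_k(s)=N^{\frac{n+1}2s}M^+(s)+N^{-\frac{n+1}2s}M^-(s)+O\big(N^{-\frac{n-1}2}\big).
\]
\item We have
\[
M^+(0)=\frac{L^S(1,\Pi,\As\otimes\chi)}{L^S(n+1,\chi)}\prod_{v\in S}M_v(\Phi_v,W_v)\ne0.
\]
\item If $I_k(0)=0$ for all $k$, then $M^-(0)=-M^+(0)$ and
\[
I_k'(0)=(n+1)M^+(0)\log N+(M^++M^-)'(0)+O\big(N^{-\frac{n-1}2}\big).
\]
This is the case when $\varepsilon(\Pi,\Omega)=-1$.
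\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1)]
Choose representatives $g$ for the support of $\Phi_S$ modulo $H(F_S)$ as follows. Their finite components lie in a fixed compact set, and $\|g_v\|\le2\|g_v\|_H$ for $v\mid\infty$. The cusp forms $\rR(g)\phi$ are then factorizable, and they are fixed by a common group $J$ containing $G_{n+1}(\cO_w)$. By \eqref{eq:growth} and (R1),
\[
\int_{H(F_S)\bs G(F_S)}|\Phi_S(g)|\,|g|^{\re s}\,\|\rR(g)\phi\|\rd g\ll1
\]
uniformly in the strip. Together with Proposition \ref{prop:decay}, this gives the convergence and holomorphy of $M^\pm$. Inserting Theorem \ref{thm:period} into \eqref{eq:unfold} gives (1).
\end{proof}

\begin{proof}[Proof of (2)]
Apply Lemma \ref{lem:euler} to $\rR(g)\phi$ at $s=0$, and integrate against $\Phi_S$. The result is non-zero by (F2) and Proposition \ref{prop:local}.
\end{proof}

\begin{proof}[Proof of (3)]
Put $s=0$ in (1) and let $k\to\infty$. We get $M^+(0)+M^-(0)=0$. The error term in (1) is holomorphic, so by Cauchy's formula its derivative at $0$ is also $O(N^{-(n-1)/2})$. Differentiating (1) at $s=0$, we obtain
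\[
I_k'(0)=\tfrac{n+1}2\big(M^+(0)-M^-(0)\big)\log N+(M^++M^-)'(0)+O\big(N^{-\frac{n-1}2}\big),
\]
which is the stated formula.

If $\varepsilon(\Pi,\Omega)=-1$, then $\Lambda(\frac12,\Pi\times\sigma)=0$ for every $\sigma$ in Proposition \ref{prop:spectral}, by \eqref{eq:parity}. Hence $I_k(0)=0$ for all $k$.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\Sigma$ be the set of Hermitian representations $\sigma$ of $G(\bA)$ that are unramified outside $S\cup\{w\}$, satisfy $\sigma_v\in\Omega_v$ for $v\in S$, and have
\[
\ord_{s=1/2}\Lambda(s,\Pi\times\sigma)=\frac{1-\varepsilon(\Pi,\Omega)}2.
\]
Let $v'\notin S\cup\{w\}$ be a split place. Then the Satake parameters of the members of $\Sigma$ at a place of $E$ above $v'$ are Zariski dense in $(\C^\times)^n/\mathfrak S_n$. In particular, $\Sigma$ is infinite.
\end{theorem}

\begin{proof}
Let $\mathsf T$ be a non-zero element of the spherical Hecke algebra of $\GL_n$ at the chosen place of $E$. We must find $\sigma\in\Sigma$ on which the eigenvalue of $\mathsf T$ is non-zero.

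Add $v'$ to $S$, with the type of kind (1), and take $\Phi_{v'}=\mathsf T\Phi_{v'}^0$. This function is fixed by $G(\cO_{v'})$. It is non-zero because $H\bs G\cong\GL_n$ over $F_{v'}$. So the results of this section apply to it, and $\mathsf T$ has a non-zero eigenvalue on every $\sigma$ with $\Theta_{k,\sigma}\ne0$.

Suppose that none of these $\sigma$ lies in $\Sigma$. By \eqref{eq:parity}, each $\Lambda(s,\Pi\times\sigma)$ then vanishes to order at least $2$ at $s=\frac12$. By Proposition \ref{prop:spectral}, $I_k(0)=I_k'(0)=0$ for all $k$. Theorem \ref{thm:moment}(3) now forces $M^+(0)=0$, which contradicts Theorem \ref{thm:moment}(2).
\end{proof}

\begin{corollary}\label{cor:main}
Theorem \ref{thm:intro2} holds.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, it suffices in each case to find a suitable family with $\varepsilon(\Pi,\Omega)=-1$.

For (1), start with any family, add an inert place at which $\Pi$ is unramified, and adjust the sign there by Lemma \ref{lem:sign}(1).

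For (2), all archimedean places are non-split. So the members of any family are regular algebraic. We adjust the sign at one archimedean place by Lemma \ref{lem:sign}(3).

For (3), let $a$ be the weight of $\Pi$ at an archimedean place, and put $b_j=\frac12-a_{n+1-j}$ for $1\le j\le n$. Then $a$ and $b$ interlace, and $\gap(b)\ge\gap(a)\ge C(n,F)$. So $\{\pi_b\}$ is a type. We use these types at the archimedean places, and adjust the sign at a finite place by Lemma \ref{lem:sign}(1) or (2).
\end{proof}

\begin{remark}
In parts (2) and (3) of Theorem \ref{thm:intro2}, both $\Pi$ and $\sigma$ are tempered at every place \cite{Car}. No local factor then has a pole at $s=\frac12$. So the finite part of the $L$-function, which is the $L$-function of the tensor product of the associated Galois representations, also has a simple zero at the center.
\end{remark}

\end{document}
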